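\documentclass[aps,prl,twocolumn]{revtex4-1}
\usepackage{amsthm,amsfonts,amsmath,amssymb,mathtools}
\usepackage[inline]{enumitem}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\def\ceq{\coloneqq}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\mn}[1]{\|#1\|_{\mathrm m}}
\begin{document}

\title{Specific heat controls ground-state entanglement:\\
area laws for interacting fermions and spins in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Leschke, Sobolev, and Spitzer [Phys.~Rev.~Lett. {\bf 112}, 160403 (2014)] proved the Gioev--Klich formula, by which the ground-state entanglement entropy of the free Fermi gas in $d$ dimensions grows as $L^{d-1}\ln L$. For interacting lattice fermions with a linear specific heat, the best general upper bound has been $L^{d-1/2}$. We prove that for \emph{every} translation-invariant finite-range Hamiltonian of lattice fermions or spins, the local entropy of a translation-invariant ground state is at most a constant times $L^{d-1}\int_0^L\dd r\,s(g/r^2)$. Here $s$ is the thermodynamic entropy density as a function of the energy density and $g$ is the strength of the local terms. Thus Sommerfeld's linear law implies the bound $L^{d-1}\ln L$ at any coupling strength, and a thermal entropy vanishing with any higher power of the temperature implies a strict area law. No spectral gap is needed. Free fermions show that both the logarithm and the threshold are optimal.
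\end{abstract}

\maketitle

How much entanglement can the ground state of an extended quantum system contain? The usual measure is the \emph{entanglement entropy} (EE), the von-Neumann entropy of the state reduced to a region of linear size $L$. In $d$ dimensions one expects an \emph{area law}, that is, an EE of order $L^{d-1}$ \cite{ECP}. For unique ground states below a spectral gap this is a theorem if $d=1$ \cite{H1,AKLV}, and a proof for $d=2$ has just appeared \cite{OAI}. Without a gap the area law may fail by a power of $L$ \cite{Irani,MS}. Metals, semi-metals, and magnets with spin waves are all gapless. So one needs some other physical property which limits their entanglement.

The benchmark is the free Fermi gas. Its Fermi surface enhances the EE to the order $L^{d-1}\ln L$ \cite{Wolf,GiKl,FZ}, with a coefficient conjectured by Gioev and Klich \cite{GiKl} and established by Leschke, Sobolev, and Spitzer \cite{LSS}. The latter authors offered their result as a point of reference for interacting fermions. Physical arguments indicate that Fermi liquids keep the order $L^{d-1}\ln L$ \cite{Swin,DSY} and, more generally, that ground-state entanglement is governed by the \emph{thermal} entropy at low temperature $T$ \cite{SS,SM}. For scale-invariant systems with dynamical exponent one and thermal entropy of order $T^\nu$, Swingle and McGreevy \cite{SM} argued that the area law holds if $\nu>1$ and is violated at most logarithmically if $\nu=1$.

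Rigorous results have stayed far from this prediction. After work of Hastings \cite{H2} and Masanes \cite{Mas} based on the density of states, Brand\~ao and Cramer \cite{BC} derived the bound $L^{d-1+1/(1+\nu)}$ from a specific heat of order $T^\nu$. For a metal this is $L^{d-1/2}$. They reached $L^{d-1}\ln L$ only for an exponentially small specific heat, and left the strict area law open even in that case. Garratt and Abanin \cite{GA} recently refined such bounds and obtained an area law for frustration-free systems with a controlled degeneracy. For general Hamiltonians these arguments cut the system along the boundary of the region. This costs an energy of order $L^{d-1}$, and states with that much energy really can be more entangled than the ground state \cite{GA}.

\paragraph{The theorem.}
We prove the predicted bounds for all $d\ge1$ and without any scaling assumption. They follow from one inequality which holds for every finite-range Hamiltonian. Its statement requires the following notions.
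\begin{enumerate}[label=(\alph*),wide,nosep]
\item Each site of $\mathbb Z^d$ carries either a spin with $q$ levels or $m$ fermion modes, in which case $q\ceq2^m$. The operators of a finite set $A$ of sites form a matrix algebra $\fA_A$, acting on a space of dimension $q^{|A|}$. An operator is \emph{even} (\emph{odd}) if it is an even (odd) polynomial in the fermionic creation and annihilation operators. All spin operators count as even. Two even or odd operators of disjoint sets commute, unless both are odd, in which case they anticommute. By \emph{monomials} we mean products of Majorana operators or, for spins, of clock and shift matrices (Pauli matrices if $q=2$). Taken up to phase factors, they form a trace-orthogonal basis of $\fA_A$ consisting of unitaries. We write $\mn O$ for the sum of the moduli of the coefficients of $O$ in this basis. This norm is submultiplicative and dominates the operator norm $\|O\|$.
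\item The dynamics is given by an arbitrary even self-adjoint operator $h\ne0$ in $\fA_X$, where $X\ceq\{0,\dots,R\}^d$ and $R\ge1$. We put $g\ceq\mn h$. An example is the Hubbard model with any coupling and chemical potential. For a cube $\Lambda$, let $H_\Lambda$ be the sum of the translates of $h$ by all $x$ with $X+x\subset\Lambda$, and let $E_\Lambda$ be its smallest eigenvalue. As $\Lambda$ grows, the limits $e_0\ceq\lim E_\Lambda/|\Lambda|$ and
\begin{equation*}
p(\beta)\ceq\lim|\Lambda|^{-1}\ln\Tr\ee^{-\beta(H_\Lambda-E_\Lambda)}\in[0,\ln q]
\end{equation*}
exist for all $\beta\ge0$ \cite{BR,AM}. The \emph{thermodynamic entropy density} at the energy density $e_0+\varepsilon$ is
\begin{equation}\label{def:s}
s(\varepsilon)\ceq\inf_{\beta\ge0}\big[\beta\varepsilon+p(\beta)\big]\,,\qquad\varepsilon\ge0\,.
\end{equation}
The free-energy density $f(T)\ceq e_0-Tp(1/T)$ is concave. The \emph{thermal entropy density} is $\sigma(T)\ceq-f'(T)$, wherever the derivative exists. Under the third law, $\sigma(0+)=0$, a specific heat $T\sigma'(T)$ of order $T^\nu$ gives $\sigma(T)=O(T^\nu)$.
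\item We consider translation-invariant states $\omega$ of the infinite lattice which vanish on odd operators. Such a state is a \emph{ground state} if $\omega(h)=e_0$. Its restriction to $\fA_A$ has a density matrix $\rho_A$ and the \emph{local entropy} $S(A)\ceq-\Tr\rho_A\ln\rho_A$, with $S(\emptyset)=0$. For pure $\omega$ this is the EE of $A$. The region $\Omega\subset\mathbb R^d$ is a bounded open set with Lipschitz boundary. That is, near each boundary point it coincides, in rotated coordinates, with the set below the graph of a Lipschitz function (with a half-line if $d=1$). We write $[G]\ceq G\cap\mathbb Z^d$ for $G\subset\mathbb R^d$.
\end{enumerate}

\begin{thm}
There is a constant $C$, depending only on $\Omega$ and $R$, such that every translation-invariant ground state satisfies
\begin{equation}\label{main}
S([L\Omega])\le C\,L^{d-1}\int_0^L\!\dd r\;s\big(g/r^2\big)
\end{equation}
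for all $L\ge1$. For a given $L$, the same holds for every state as in \emph{(c)} with $\omega(h)\le e_0+g/L^2$. In particular, if $\sigma(T)=O(T^\nu)$ as $T\downarrow0$ for some $\nu>0$, then, as $L\to\infty$,
\begin{equation}\label{cases}
S([L\Omega])=\begin{cases}
O\big(L^{d-1}\big)&\text{if }\nu>1\,,\\[2pt]
O\big(L^{d-1}\ln L\big)&\text{if }\nu=1\,,\\[2pt]
O\big(L^{d-1+\frac{1-\nu}{1+\nu}}\big)&\text{if }\nu<1\,.
\end{cases}
\end{equation}
\end{thm}

\noindent Some remarks precede the proof.
\begin{enumerate}[label=(\roman*),wide,nosep]
\item To obtain \eqref{cases} from \eqref{main}, note that $p(\beta)=\beta\int_0^{1/\beta}\dd T\,\sigma(T)=O(\beta^{-\nu})$. The choice $\beta=\varepsilon^{-1/(1+\nu)}$ in \eqref{def:s} gives $s(\varepsilon)=O(\varepsilon^{\nu/(1+\nu)})$. So the integrand in \eqref{main} is bounded and of order $r^{-2\nu/(1+\nu)}$.
\item The thermodynamic signature of a Fermi liquid is \emph{Sommerfeld's law} $\sigma(T)=\gamma T+o(T)$. It gives $s(\varepsilon)\le\sqrt{2\gamma\varepsilon}+o(\sqrt\varepsilon)$ and hence
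\begin{equation}\label{sommerfeld}
\limsup_{L\to\infty}\frac{S([L\Omega])}{L^{d-1}\ln L}\le C\sqrt{2\gamma g}\,.
\end{equation}
Neither quasi-particles nor weak coupling are used. The case $\nu>1$ includes the behavior expected of Dirac and Weyl semi-metals, ordered antiferromagnets, and conformal critical points for $d\ge2$, where $\nu=d$. It also includes an exponentially small specific heat. For infinite-volume ground states this answers the question left open in \cite{BC}.
\item Free lattice fermions with a regular Fermi surface have $\nu=1$, and their EE for cubes is at least a positive constant times $L^{d-1}\ln L$ \cite{Wolf,FZ}. Therefore neither the logarithm nor the threshold $\nu=1$ in \eqref{cases} can be improved. Conversely, \eqref{sommerfeld} with $\gamma=0$ shows that any model with a translation-invariant ground state of this much entropy has $\limsup_{T\downarrow0}\sigma(T)/T>0$.
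\item The ground state need not be unique, pure, or frustration-free. The bounds also hold for the R\'enyi entropies of all orders $\alpha\ge1$, because these do not exceed $S$. Periodic systems, such as interacting fermions in a magnetic field of rational flux, are covered by treating a unit cell as one site.
\end{enumerate}

\paragraph{Proof of the theorem.}
The core of the proof is an inequality for finite systems, in which neither geometry nor translation invariance plays a role. We say that a set $A$ \emph{cuts} a set $X$ if $X$ meets both $A$ and its complement.

\begin{lem}
Let $\Lambda$ be a finite set of sites and let $H=\sum_ih_i$ be a finite sum of even self-adjoint operators $h_i\in\fA_{X_i}$, $X_i\subset\Lambda$. Suppose that the smallest eigenvalue of $H$ is zero, and let $J>0$ satisfy $J\ge\sum_i\mn{h_i}$. Put $Z(\beta)\ceq\Tr\ee^{-\beta H}$ and $\cS(E)\ceq\inf_{\beta\ge0}[\beta E+\ln Z(\beta)]$. Let $\ell\ge1$ be an integer and $\cF$ a family of non-empty subsets of $\Lambda$ such that
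\begin{enumerate}[label=\emph{(F\arabic*)},nosep]
\item any two members are nested or disjoint,
\item each site lies in at most $\ell$ members,
\item each $X_i$ is cut by at most one member.
\end{enumerate}
Then the local entropies of every even density matrix $\rho\in\fA_\Lambda$ with $\Tr\rho H\le J/\ell^2$ satisfy
\begin{equation}\label{finite}
\sum_{A\in\cF}S(A)\le16\int_0^\ell\!\dd r\;\cS\big(J/r^2\big)\,.
\end{equation}
\end{lem}

We first deduce \eqref{main} from the lemma. Let $\ell$ be the integer part of $L$, so that $L/2\le\ell\le L$. Put $B_k\ceq\{-k,\dots,k\}^d$ and
\begin{equation*}
I_L\ceq L^{d-1}\int_0^L\!\dd r\;s(g/r^2)\,.
\end{equation*}
In this part, $c$ and $C$ denote varying constants which depend only on $\Omega$ and $R$.

Call non-empty sets $A_1,\dots,A_\ell\subset\mathbb Z^d$ a \emph{chain} if $A_j+B_R\subset A_{j+1}$ for $j<\ell$ and if $A_\ell$ lies in a cube with $N\le cL$ sites per side. We claim that every chain satisfies
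\begin{equation}\label{chain}
\min_jS(A_j)\le C\,I_L\,.
\end{equation}
Let $\Lambda$ be a cube made up of $k^d$ cubic cells of side $N+R$. Place a translate of the chain at the same position in each cell, and let $\cF$ consist of the resulting $k^d\ell$ sets. Then (F1) and (F2) hold. A translate of $X$ meets the chain of at most one cell, and if it meets $A_j$, then it lies inside all later sets of that chain. This gives (F3). We take $H=H_\Lambda-E_\Lambda$, with empty support for the constant term, and $J=2g|\Lambda|$. The energy condition holds for large $k$, because $\omega(H)\le g|\Lambda|/L^2+o(|\Lambda|)$. By translation invariance, \eqref{finite} becomes
\begin{equation*}
\frac1{(N+R)^{d}}\sum_{j=1}^\ell S(A_j)\le16\int_0^\ell\!\dd r\;\frac{\cS(2g|\Lambda|/r^2)}{|\Lambda|}\,.
\end{equation*}
The integrand is at most $\ln q$. Its upper limit as $k\to\infty$ is at most $2g\beta/r^2+p(\beta)$ for each $\beta\ge0$, hence at most $2s(g/r^2)$. Fatou's lemma now yields \eqref{chain}.

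To pass from the best set of a chain to a prescribed set we use strong subadditivity,
\begin{equation}\label{ssa}
S(A\cup A')+S(A\cap A')\le S(A)+S(A')\,,
\end{equation}
which holds for all finite $A,A'$, both for spins \cite{LR} and for fermions \cite{AM}. By \eqref{ssa} and translation invariance, the entropy of a box is a concave function of each side length. Being non-negative, it is non-decreasing in each side length. If $A$ is a box with sides at most $cL$, then \eqref{chain} for the chain of boxes $A+B_{jR}$ therefore gives
\begin{equation}\label{box}
S(A)\le C\,I_L\,.
\end{equation}

Now cover the closure of $\Omega$ by finitely many open axis-parallel cubes $Q$ such that either $Q\subset\Omega$ or $\Omega\cap Q=G\cap Q$, where $G$ is the set below a rotated Lipschitz graph. By \eqref{ssa} and \eqref{box} it suffices to estimate $S(A)$ for a non-empty set of the form $A=[LG]\cap[LQ]$. The Lipschitz property provides a non-empty open cone $K$ with $G-K\subset G$. Fix $v\in\mathbb Z^d$ with $v-B_R\subset K$. Then $[LG]+B_R\subset[LG]+v$ for all $L$. With $R'\ceq R+\max_i|v_i|$, the sets
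\begin{equation*}
A_j\ceq\big([LG]+jv\big)\cap\big([LQ]+B_{jR'}\big)
\end{equation*}
form a chain, and $A_j\cap([LQ]+jv)=A+jv$. So \eqref{ssa} gives $S(A)\le S(A_j)+S([LQ])$ for every $j$. Together with \eqref{chain} and \eqref{box} this proves \eqref{main}.

\paragraph{Proof of the lemma.}
We construct a weighted norm which measures the entanglement of an operator across all members of $\cF$ at once. With the full weight, the norm of $\ee^{-zH}$ grows at most as $\ee^{J|z|}$ (Step~1). With no weight, it is given by the partition function. A fraction $1/\ell$ of the weight suffices to bound the entropies (Step~2). We reach this fraction by interpolating along a curve of complex temperatures (Step~3).

The weight is built from the symmetric group acting on replicas. That its irreducible representations measure entropies goes back to spectrum estimation \cite{KW}. The commuting projections for nested or disjoint sets are taken from Christandl, Vrana, and Zuiddam \cite{CVZ}, and related weighted functionals appear in \cite{Vrana}. Replicas and nested regions are also central to \cite{OAI}, where they are combined with a spectral gap. Sharing the cost of a function of $H$ among parallel cuts is an idea of \cite{AKLV}. Step~3 is an instance of Stein's interpolation method \cite{Stein}. We prove all the estimates we need.

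\emph{Replicas.} Consider the system with sites $\Lambda\times\{1,\dots,n\}$ and put $\fB_A\ceq\fA_{A\times\{1,\dots,n\}}$. We regard $\fB_A$ as a Hilbert space with the Hilbert--Schmidt norm $\|\cdot\|_2$ of its own matrix trace. For disjoint $A$ and $A'$, multiplication identifies $\fB_A\otimes\fB_{A'}$ unitarily with $\fB_{A\cup A'}$, as one sees on monomials. For even $O\in\fA_\Lambda$ we denote by $O^{\otimes n}\in\fB_\Lambda$ the product of its $n$ commuting replicas. Then $\|O^{\otimes n}\|_2=\|O\|_2^n$ and $\mn{O^{\otimes n}}\le\mn O^n$. The symbol $\lesssim$ means $\le$ up to a factor which is polynomial in $n$. This polynomial may depend on the finite system and on the integer $M$ introduced below, but on nothing else.

For a permutation $\pi$ of $\{1,\dots,n\}$, let $U_A(\pi)\in\fB_A$ be the even unitary which permutes the replicas of the sites in $A$. For fermions it is the second quantization of that permutation. Both $U_A$ and
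\begin{equation*}
V_A(\pi)F\ceq U_A(\pi)\,F\,U_A(\pi)^*\,,\qquad F\in\fB_\Lambda\,,
\end{equation*}
are unitary representations of the symmetric group. The latter acts only on the first factor of $\fB_A\otimes\fB_{\Lambda\setminus A}$. We call $F$ \emph{symmetric} if it is invariant under $V_\Lambda$. Let $d_\lambda$ be the dimension of the irreducible representation $\lambda$. We define $D_A\in\fB_A$ to be multiplication by $d_\lambda$ on the $\lambda$-isotypic subspace of $U_A$, for each $\lambda$. The linear map $\cD_A:\fB_\Lambda\to\fB_\Lambda$ is defined in the same way from $V_A$.

We need two elementary facts. First, an isotypic projection of $U_A$ is a linear combination of the $U_A(\pi)$ and commutes with all of them. If $A\subset A'$, it also commutes with $U_{A'}(\pi)=U_A(\pi)U_{A'\setminus A}(\pi)$. If $A\cap A'=\emptyset$, it commutes with $U_{A'}(\pi)$ by evenness. So by (F1) the isotypic projections of all $U_A$, $A\in\cF$, commute. The same is true for the $V_A$, and their isotypic projections preserve symmetry. Hence
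\begin{equation*}
D\ceq\prod_{A\in\cF}D_A\quad\text{and}\quad W\ceq\prod_{A\in\cF}\cD_A^{1/2}
\end{equation*}
are positive and invertible, and $W\openone=\openone$.

Second, the number of irreducible summands, counted with multiplicity, is $\lesssim1$, both for $U_A$ on the defining space of $\fB_A$ and for $V_A$ on $\fB_A$. Indeed, each of these representations permutes, up to phases, a basis labeled by the words of length $n$ over $a\le q^{2|A|}$ letters. An operator commuting with it is determined by one matrix element for each orbit of pairs of words. So the commutant has dimension at most $(n+1)^{a^2}$, and this dimension is the sum of the squared multiplicities. In particular, the trace in $\fB_A$ satisfies
\begin{equation}\label{traceD}
\Tr D_A^{-1}\lesssim1\,.
\end{equation}

\emph{Step 1: Growth of the weighted norm.} We claim that
\begin{equation}\label{gate}
\big\|W(O^{\otimes n}F)\big\|_2\lesssim\mn O^n\,\|WF\|_2
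\end{equation}
for all even $O\in\fA_{X_i}$ and all symmetric $F$. Note that $O^{\otimes n}F$ is again symmetric. If $A$ does not cut $X_i$, then $O^{\otimes n}$ commutes with every $U_A(\pi)$, so left multiplication by $O^{\otimes n}$ commutes with $\cD_A$. If no member of $\cF$ cuts $X_i$, then \eqref{gate} follows from $\|O\|\le\mn O$. Otherwise, by (F3), exactly one member $A$ cuts $X_i$. We absorb the other factors of $W$ into $F$, which stays symmetric. It remains to prove \eqref{gate} with $\cD_A^{1/2}$ in place of $W$.

Let $\|F\|_A$ be the sum of the Schmidt coefficients of the vector $F\in\fB_A\otimes\fB_{\Lambda\setminus A}$. This is a norm. For symmetric $F$, the reduced density operator of this vector on the first factor commutes with $V_A$. Thus $\fB_A$ is an orthogonal sum of irreducible subspaces, of dimensions $\delta_k$ say, on each of which the Schmidt coefficient has a constant value $\kappa_k$. We obtain
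\begin{equation*}
\|F\|_A=\sum_k\delta_k\kappa_k\,,\qquad\big\|\cD_A^{1/2}F\big\|_2^2=\sum_k(\delta_k\kappa_k)^2\,.
\end{equation*}
The number of terms is $\lesssim1$, so that
\begin{equation}\label{equiv}
\big\|\cD_A^{1/2}F\big\|_2\le\|F\|_A\lesssim\big\|\cD_A^{1/2}F\big\|_2\,.
\end{equation}
Now let $u,w\in\fB_A$ and $u',w'\in\fB_{\Lambda\setminus A}$ be monomials. Then $(uu')(ww')=\pm(uw)(u'w')$, with a sign depending only on the parities of $u'$ and $w$. So left multiplication by the monomial $uu'$ is a tensor product of two unitary maps and preserves $\|\cdot\|_A$. The triangle inequality gives $\|O^{\otimes n}F\|_A\le\mn O^n\|F\|_A$. With \eqref{equiv} this proves \eqref{gate}.

Fix an integer $M\ge1$ and an ordering of the terms $h_i$, and consider the Lie--Trotter product
\begin{equation*}
Y(z)\ceq\Big(\prod_i\ee^{-zh_i/M}\Big)^M\,,\qquad z\in\mathbb C\,.
\end{equation*}
It is even, invertible, and entire in $z$. We apply \eqref{gate} once for each factor, starting from $F=\openone$ and using $\mn{\ee^{-zh_i/M}}\le\ee^{|z|\mn{h_i}/M}$. Uniformly in $z$, this yields
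\begin{equation}\label{growth}
\big\|W\,Y(z)^{\otimes n}\big\|_2^2\lesssim\big[Z(0)\,\ee^{2J|z|}\big]^n\,.
\end{equation}

\emph{Step 2: From the weighted norm to entropies.} We claim that
\begin{equation}\label{compare}
\big\|D^{\theta/2}F\big\|\lesssim\big\|W^\theta F\big\|_2
\end{equation}
for all $F\in\fB_\Lambda$ and $0\le\theta\le1/\ell$. Only polynomially many joint isotypic subspaces occur, for the $V_A$ as well as for the $U_A$. So we may assume that $F$ lies in the joint isotypic subspace of the $V_A$ with labels $(\lambda_A)_{A\in\cF}$. It then suffices to show that
\begin{equation}\label{block}
\|PF\|^2\lesssim\|F\|_2^2\prod_{A\in\cF}\big(d_{\lambda_A}/d_{\mu_A}\big)^\theta
\end{equation}
for the joint isotypic projection $P$ of the $U_A$ with any labels $(\mu_A)_{A\in\cF}$.

Let the layer $\cF_j$ consist of those members of $\cF$ which are contained in exactly $j$ members, counting themselves. By (F1) and (F2), the layers $\cF_1,\dots,\cF_\ell$ partition $\cF$, and each consists of disjoint sets. We show for each $j$ that
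\begin{equation}\label{layer}
\|PF\|^2\lesssim\|F\|_2^2\prod_{A\in\cF_j}d_{\lambda_A}/d_{\mu_A}\,.
\end{equation}
Then \eqref{block} is the geometric mean of these $\ell$ bounds, each with weight $\theta$, and of the trivial bound $\|PF\|^2\le\|F\|_2^2$, with weight $1-\ell\theta$.

Write $\cF_j=\{A_1,\dots,A_k\}$. The $\lambda_{A_i}$-isotypic subspace of $V_{A_i}$ in $\fB_{A_i}$ has dimension $\lesssim d_{\lambda_{A_i}}$. As $V_{A_i}$ preserves parity, this subspace has an orthonormal basis $(w_{i,a})_a$ whose elements are even or odd. The even non-negative operator
\begin{equation*}
N_i\ceq\sum_aw_{i,a}^{\phantom*}w_{i,a}^*\in\fB_{A_i}
\end{equation*}
is the same for all orthonormal bases of that subspace. Therefore it commutes with $U_{A_i}$. Each of its eigenvalues on the $\mu$-isotypic subspace of $U_{A_i}$ then has multiplicity at least $d_\mu$. Hence
\begin{equation}\label{Nbound}
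N_i\le(\Tr N_i)\,D_{A_i}^{-1}\lesssim d_{\lambda_{A_i}}D_{A_i}^{-1}\,.
\end{equation}
We expand $F=\sum_{\mathbf a}w_{\mathbf a}y_{\mathbf a}$ with $w_{\mathbf a}\ceq w_{1,a_1}\cdots w_{k,a_k}$ and $y_{\mathbf a}\in\fB_{\Lambda\setminus(A_1\cup\dots\cup A_k)}$. Here $\sum_{\mathbf a}\|y_{\mathbf a}\|^2\le\sum_{\mathbf a}\|y_{\mathbf a}\|_2^2=\|F\|_2^2$. For every vector $\psi$ we have $\|F^*\psi\|\le\sum_{\mathbf a}\|y_{\mathbf a}\|\,\|w_{\mathbf a}^*\psi\|$. The Cauchy--Schwarz inequality and the evenness of the $N_i$ give
\begin{equation*}
FF^*\le\|F\|_2^2\sum_{\mathbf a}w_{\mathbf a}^{\phantom*}w_{\mathbf a}^*=\|F\|_2^2\,N_1\cdots N_k\,.
\end{equation*}
The inequalities \eqref{Nbound} may be multiplied, because the operators with different $i$ commute. Multiplying the result by $P$ from both sides proves \eqref{layer} and hence \eqref{compare}.

Now take $F=Y^{\otimes n}$ with $Y=Y(z)$. We have $FF^*\le\|D^{\theta/2}F\|^2D^{-\theta}$. Since the logarithm is operator monotone, \eqref{compare} implies
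\begin{equation*}
\ln(FF^*)+\theta\sum_{A\in\cF}\ln D_A\le\ln\|W^\theta F\|_2^2+O(\ln n)\,.
\end{equation*}
We take the expectation $\langle\,\cdot\,\rangle$ in the state $\rho^{\otimes n}$. Its restriction to $\fB_A$ has the entropy $nS(A)$. The Gibbs variational inequality gives $nS(A)\le\langle\ln D_A\rangle+\ln\Tr D_A^{-1}$. With \eqref{traceD} we arrive at
\begin{multline}\label{entropy}
\theta\sum_{A\in\cF}S(A)\le-\Tr\rho\ln(YY^*)\\
+\frac1n\ln\big\|W^\theta\,Y^{\otimes n}\big\|_2^2+O\Big(\frac{\ln n}n\Big)\,.
\end{multline}

\emph{Step 3: Interpolation.} Let $r_k\ceq2^k$ for $k=0,\dots,k_*$, where $r_{k_*}\le\ell<2r_{k_*}$. For arbitrary $\beta_0,\dots,\beta_{k_*}\ge0$ we define
\begin{equation}\label{curve}
\theta(\zeta)\ceq\frac{2+\zeta}{2(1+\zeta)^2}\,,\qquad b(\zeta)\ceq\sum_{k=0}^{k_*}\frac{\beta_k\,\zeta}{\zeta+r_k}\,.
\end{equation}
Both functions are bounded and holomorphic on the closed half-plane $\re\zeta\ge0$. For real $t$ one computes
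\begin{equation*}
\eta(t)\ceq\re\theta(\ii t)=\frac1{(1+t^2)^2}\in\,]0,1]\,.
\end{equation*}
Moreover, $2\ell\theta(\ell)=1-(1+\ell)^{-2}$, so that
\begin{equation}\label{theta}
3/8\le\ell\,\theta(\ell)\le1/2\,.
\end{equation}
The function $F(\zeta)\ceq W^{\theta(\zeta)}\,Y(b(\zeta))^{\otimes n}$ is holomorphic, and its norm is bounded above and away from zero on the half-plane. Thus $\ln\|F(\zeta)\|_2^2$ is bounded, continuous, and subharmonic there. It is therefore dominated by its Poisson integral,
\begin{equation}\label{poisson}
\ln\|F(\ell)\|_2^2\le\int_{\mathbb R}\dd\mu(t)\,\ln\|F(\ii t)\|_2^2\,,
\end{equation}
with the probability measure $\dd\mu(t)\ceq\ell\,\dd t/[\pi(\ell^2+t^2)]$. Imaginary powers of $W$ are unitary. H\"older's inequality in an eigenbasis of $W$ gives $\|W^\eta F\|_2\le\|F\|_2^{1-\eta}\|WF\|_2^\eta$ for every $F$. By \eqref{growth} we get, uniformly in $t$,
\begin{multline}\label{boundary}
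\frac1n\ln\|F(\ii t)\|_2^2\le\big(1-\eta(t)\big)\ln\big\|Y(b(\ii t))\big\|_2^2\\
+\eta(t)\big[\ln Z(0)+2J|b(\ii t)|\big]+O\Big(\frac{\ln n}n\Big)\,.
\end{multline}

We insert \eqref{poisson} and \eqref{boundary} into \eqref{entropy} with $\theta=\theta(\ell)$ and $z=b(\ell)$, as \eqref{theta} permits. First we let $n\to\infty$, which removes the error terms. Then we let $M\to\infty$, so that $Y(z)\to\ee^{-zH}$ uniformly for bounded $z$. Since $\|\ee^{-zH}\|_2^2=Z(2\re z)\ge1$ and $\Tr\rho H\le J/\ell^2$, the result is
\begin{multline}\label{result}
\theta(\ell)\sum_{A\in\cF}S(A)\le\frac{2J\,b(\ell)}{\ell^2}+\int\!\dd\mu(t)\ln Z\big(2\re b(\ii t)\big)\\
+\int\!\dd\mu(t)\,\eta(t)\big[\ln Z(0)+2J|b(\ii t)|\big]\,.
\end{multline}
Call the right-hand side $\Phi$. An elementary calculation, given in the Appendix, shows that
\begin{equation}\label{inf}
\inf_{\beta_0,\dots,\beta_{k_*}}\Phi\le\frac6\ell\int_0^\ell\!\dd r\;\cS\big(J/r^2\big)\,.
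\end{equation}
By \eqref{theta} this proves \eqref{finite}. The proofs of the lemma and of the theorem are now complete.

\paragraph{Concluding remarks.}
Inequality \eqref{main} bounds the entanglement of a translation-invariant ground state by the bulk equation of state, for all finite-range lattice models of fermions or spins and for all Lipschitz regions. In this class the order $L^{d-1}\ln L$ of the free Fermi gas is the largest one compatible with Sommerfeld's law, however strong the interaction. The lemma also applies without translation invariance, for example with disorder, where it bounds the entropy averaged over parallel cuts.

Several questions remain open. While \eqref{main} is unconditional, the low-temperature behavior of $\sigma$ is an input to \eqref{cases}, and we do not derive it for any particular interacting model. We obtain the order of growth as an upper bound, but not the Gioev--Klich coefficient which is predicted to persist for Fermi liquids \cite{DSY}. We do not know whether the exponent for $\nu<1$ is optimal; for scale-invariant systems with a dynamical exponent larger than one, Ref.~\cite{SM} suggests stronger bounds. Finally, the proof uses the finite range and the finite number of states per site. Long-range forces, particles in the continuum, and R\'enyi orders $\alpha<1$ are not covered.

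\vspace{1em}
\noindent APPENDIX: Derivation of \eqref{inf}

\vspace{1em}\noindent
Put $\tau\ceq\sum_k\beta_k/r_k$. Then $|b(\zeta)|\le\tau|\zeta|$ for $\re\zeta\ge0$, so the first term of $\Phi$ is at most $2J\tau/\ell$. The density of $\mu$ is at most $1/(\pi\ell)$, while $\int\dd t\,\eta(t)=\pi/2$ and $\int\dd t\,|t|\eta(t)=1$. So the third term is at most
\begin{equation*}
\frac1\ell\Big[\frac12\ln Z(0)+\frac2\pi J\tau\Big]\,.
\end{equation*}
For the second term we use that $\ln Z$ is non-negative and non-increasing, and that
\begin{equation*}
2\re b(\ii t)=\sum_j\frac{2\beta_j\,t^2}{t^2+r_j^2}\ge\beta_k\quad\text{if }|t|\ge r_k\,.
\end{equation*}
The set $|t|<1$ has $\mu$-measure at most $2/(\pi\ell)$. For $k<k_*$ the set $r_k\le|t|<r_{k+1}$ has measure at most $2r_k/(\pi\ell)$. The remaining set $|t|\ge r_{k_*}$ has measure at most $1<2r_{k_*}/\ell$. So the second term is at most
\begin{equation*}
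\frac1\ell\Big[\frac2\pi\ln Z(0)+2\sum_kr_k\ln Z(\beta_k)\Big]\,.
\end{equation*}
Adding the three contributions gives
\begin{equation*}
\ell\,\Phi\le3\ln Z(0)+3\sum_kr_k\Big[\beta_k\frac J{r_k^2}+\ln Z(\beta_k)\Big]\,.
\end{equation*}
The infimum over $\beta_k$ turns the square bracket into $\cS(J/r_k^2)$. The function $r\mapsto\cS(J/r^2)$ is non-negative and non-increasing. For $r\le1$ it equals $\ln Z(0)$, because $\|H\|\le J$. Hence
\begin{align*}
\ln Z(0)&=2\int_0^{1/2}\!\dd r\;\cS(J/r^2)\,,\\
r_k\,\cS(J/r_k^2)&\le2\int_{r_k/2}^{r_k}\!\dd r\;\cS(J/r^2)\,.
\end{align*}
These intervals fill $[0,r_{k_*}]\subset[0,\ell]$ without overlap, and \eqref{inf} follows.

\end{document}
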